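\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}

\newcommand{\db}{\overline\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Ca}{\mathcal C}
\newcommand{\Be}{\mathcal B}
\newcommand{\Sc}{\mathcal S}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\ep}{\varepsilon}
\newcommand{\ov}{\overline}

\begin{document}

\title{Hydrodynamic limit for the defocusing Davey--Stewartson II equation with ergodic initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the defocusing Davey--Stewartson II equation on the Euler scale. The data are slowly modulated stationary ergodic random fields of finite variance and arbitrary amplitude. We show that every stationary ergodic field has a nonlinear power spectrum. We then prove that, almost surely and for all times, the mass density converges to a deterministic limit, which is computed from this spectrum by a nonlinear Beltrami equation. For smooth fields the same holds for momentum and energy. The main tool is a Jacobian estimate for logarithms of complex geometric optics solutions.
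\end{abstract}

\section{Introduction}

Let $z=x_1+ix_2$, $\partial=\frac12(\partial_{x_1}-i\partial_{x_2})$, $\db=\frac12(\partial_{x_1}+i\partial_{x_2})$, and let $\Be=\partial\db^{-1}$ be the Beurling transform. The defocusing Davey--Stewartson II equation is
\begin{equation}\label{DS}
i\partial_tu+\tfrac12(\partial^2+\db^2)u=2u\,\re\Be(|u|^2).
\end{equation}
It is a completely integrable Hamiltonian equation, and it is globally well posed in $L^2(\C)$ (Nachman, Regev and Tataru \cite{NRT}).

Let $(\Omega,\mathbb P)$ be a probability space with a measurable, measure preserving, ergodic action $T_y$, $y\in\C$. Let $Q(z,\omega)$ vanish for $|z|\ge R$. We put $q^\ep(t,z)=u(t/\ep,z/\ep)$, where $u$ is the solution of (\ref{DS}) for which
\begin{equation}\label{data}
q^\ep(0,z)=Q(z,T_{z/\ep}\omega).
\end{equation}
Thus $u(0)$ is a random wave field with amplitude and wavelength of order one, and its statistics vary on the scale $1/\ep$.

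\medskip
\noindent{\bf Hydrodynamic limit problem.} {\it Show that the conserved densities of $q^\ep(t)$ have deterministic limits as $\ep\to0$, and compute them from the local statistics of the data.}
\medskip

For the linear equation the answer is free transport of the Wigner measure (Lions and Paul \cite{LP}). If $\nu(z,k)$ is the local power spectrum with respect to the waves $e^{kz-\ov k\ov z}$, then the limit density at $x\in\C$ is $\int\nu(x+itk,k)\,dk$. In (\ref{DS}) the nonlinearity is as strong as the dispersion and acts for a time $1/\ep$. Moreover the mass of $u$ is of order $\ep^{-2}$, and the constants in the estimates of \cite{NRT} depend on the mass.

\medskip
\noindent{\bf Earlier results.}\\
{\bf One space dimension.} The general theory for integrable systems is described by Spohn \cite{Sp}. Hydrodynamic limits were proved by Boldrighini, Dobrushin and Sukhov \cite{BDS} for hard rods, by Croydon and Sasada \cite{CS} for the box-ball system, and recently by Aggarwal and Nicoletti \cite{AN} for the Toda lattice. Weak limits for slowly varying deterministic data go back to Lax and Levermore \cite{LL}.\\
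{\bf Two space dimensions.} The review of Suret {\it et al.} \cite[Section VIII]{Su} lists as open both the rigorous justification of the kinetic description of soliton gases and its extension to the Kadomtsev--Petviashvili (KP) and Davey--Stewartson equations. Kinetic equations for KP line solitons were formulated in \cite{BBD}, and Whitham equations for periodic Davey--Stewartson waves in \cite{BCL}. The zero dispersion limit of KP-II is treated in \cite{KP}. For (\ref{DS}) with WKB data, Assainova, Klein, McLaughlin and Miller \cite{AKMM} derived an eikonal equation for the direct scattering problem and solved it for large spectral parameter. We know of no earlier limit theorem for (\ref{DS}) with data that are random on the microscopic scale.

\medskip
In this article we\\
(i) attach to each stationary ergodic field of finite variance a nonlinear power spectrum $\nu(k)$, with $0\le\nu\le1/\pi$ (Theorem \ref{Tspec});\\
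(ii) prove the hydrodynamic limit, almost surely and for all $t>0$, with no smallness or mixing assumption (Theorem \ref{Tmain});\\
(iii) obtain a nonlinear substitute for Wigner measures, which applies to any $L^2$-bounded family of data supported in a fixed disc (Theorems \ref{Tlaw} and \ref{Tprop}).

The limit is found as follows. Let $\nu(z,k)$ be the nonlinear power spectrum of $Q(z,\cdot)$. For given $t$ and $x$ solve
$$
\db f=\int\frac{\nu(z,k)}{\partial f-k}\,dk,\qquad
f(z)=-\frac{i(z-x)^2}{2t}+\frac{m_1(t,x)}z+\frac{m_2(t,x)}{z^2}+\cdots\quad(|z|>R).
$$
Then $|q^\ep(t,x)|^2\rightharpoonup\frac it\,\db_xm_1(t,x)$. The next two coefficients give momentum and energy, and the whole series gives all holomorphic moments of the local spectrum at time $t$.

\medskip
\noindent{\bf Outline of the proof.}
\begin{itemize}
\item The pseudo-conformal symmetry of (\ref{DS}) (see Ozawa \cite{Oz}) and the long time asymptotics of Perry \cite{Pe} express $q^\ep(t)$ through complex geometric optics solutions of $\ep\db\Theta=q^\ep(0)\ov\Theta$ with quadratic phase. Such phases were introduced in inverse problems by Bukhgeim \cite{Bu}. Their link with the linear part of (\ref{DS}) was used by Astala, Faraco and Rogers \cite{AFR}.
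\item These solutions have no zeros. As Astala and P\"aiv\"arinta \cite{AP} did for the Beltrami equation, we pass to the logarithm $f=\ep\log\Theta$. The difference of two logarithms has a nonnegative Jacobian wherever its imaginary part lies in $\pi\ep\mathbb Z$. We deduce that the difference of their weak limits has a nonnegative Jacobian almost everywhere.
\item Hence all weak limits solve one equation $\db f=H(z,\partial f)$. This step follows Minty's method \cite{Mi} and the $G$-convergence of monotone operators \cite{CDD}.
\item For ergodic data we identify $H$ by comparison with solutions on large discs, averaged over the position of the disc. The function $H$ is a planar analogue of the Floquet exponent of Johnson and Moser \cite{JM}.
\end{itemize}

The sections are as follows.
\begin{itemize}
\item \S2. Complex geometric optics solutions and a formula for the flow.
\item \S3. The Jacobian estimate and dispersion laws.
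\item \S4. The limit at positive times.
\item \S5. Hydrodynamic limit for ergodic data.
\item \S6. Appendix.
\end{itemize}

\noindent{\bf Notations.} Integrals over $\C$ are taken with respect to area. We write $B_R=\{|z|<R\}$, and $\langle w\rangle_B$ for the mean of $w$ over a disc $B$. Functions in $L^2(B)$ are extended by zero. The Cauchy transform is $\Ca w(z)=\frac1\pi\int\frac{w(\zeta)}{z-\zeta}d\zeta$. The operator $\Be=\partial\Ca$ is unitary on $L^2$ and bounded on $L^4$. It satisfies $\int v\,\Be w=\int w\,\Be v$, and $\Be1_B=0$ on every disc $B$ (see \cite[Chapter 4]{AIM}). Hence
\begin{equation}\label{mean}
\langle\Be w\rangle_B=0\quad\mbox{for }w\in L^2(B).
\end{equation}
We set $df=(\partial f,\db f)$. For $X,Y\in\C^2$ we set $J(X,Y)=\re(X_1\ov Y_1-X_2\ov Y_2)$ and $J(X)=J(X,X)$, so that $J(df)$ is the Jacobian of $f$. If $f_n\rightharpoonup f$ and $g_n\rightharpoonup g$ in $H^1$, then $J(df_n,dg_n)\to J(df,dg)$ in distributions. Vague convergence means convergence against continuous functions with compact support.

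\section{Complex geometric optics solutions and a formula for the flow}

We use four known results.

\medskip
\noindent{\bf (A)} (Beals and Coifman \cite{BC}, Sung \cite{Sung}; see also \cite{Pe}.) For $p\in C_0^\infty(\C)$ and $k\in\C$ the problem
$$
\db\Psi=p\ov\Phi,\qquad\db\Phi=p\ov\Psi,\qquad e^{-kz}(\Psi,\Phi)\to(1,0)\quad\mbox{as }z\to\infty
$$
has a unique solution, which is smooth in $(z,k)$. The scattering transform $s(k)=\Sc p(k)=\frac1\pi\int e^{-kz}p\ov\Psi\,dz$ is a Schwartz function, and
\begin{equation}\label{dk}
\db_k\Psi=\ov s\,\Phi,\qquad\partial_k\Phi=s\,\Psi.
\end{equation}
{\bf (B)} (\cite[Theorems 1.2 and 1.4]{NRT}.) The map $\Sc$ and the flow maps of (\ref{DS}) extend to continuous, norm preserving maps of $L^2(\C)$. Solutions are unique in $C_tL^2\cap L^4_{t,z}$.\\
{\bf (C)} (\cite[Section 1 and Theorem 1.3]{Pe}.) If $u(0)=p\in C_0^\infty$, then $u$ is a classical solution with values in the Schwartz class. As $\tau\to\infty$, uniformly in $w$,
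$$
u(\tau,w)=\frac1{\pi\tau}\int e^{i\re(w-z)^2/\tau}u_+(z)\,dz+o(1/\tau),\quad\mbox{where}\quad\frac1\pi\int e^{\ov k\ov z-kz}u_+\,dz=\Sc p(k).
$$
In the notation of \cite{Pe}, the solution is $2u(4\tau)$ and its scattering transform at $\tau=0$ is $2\Sc p$.\\
{\bf (D)} (Brown and Uhlmann \cite[Corollary 3.11]{BU}.) If $h\in L^4(\C)$ and $\db h=\alpha\ov h$ with $\alpha\in L^2(\C)$, then $h=0$.

\begin{proposition}\label{Pflow}
Let $q^\ep(0)=q\in L^2(\C)$ and $t>0$. Then
\begin{equation}\label{flow}
q^\ep(t,x)=\frac1t\,e^{i\re x^2/(\ep t)}\,\Sc p\Big(\frac{ix}{\ep t}\Big),\qquad p(z)=\frac1\ep\,e^{i\re z^2/(\ep t)}q(z).
\end{equation}
\end{proposition}

\noindent{\bf Proof.} By (B) we may assume $q\in C_0^\infty$. The function $v(\tau,z)=\ep^{-1}q^\ep(\tau/\ep,z)$ solves (\ref{DS}). Put $T=\ep t$, $\lambda=T/(\tau+T)$ and
$$
\widetilde v(\tau,w)=\lambda\,e^{i\re w^2/(\tau+T)}\,v(\lambda\tau,\lambda w),\qquad\tau\ge0.
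$$
This is the pseudo-conformal transformation. It commutes with the left-hand side of (\ref{DS}) up to the factor $\lambda^2$. The same holds for the right-hand side, because $\Be$ commutes with dilations. So $\widetilde v$ is the solution with data $p$. Since $u_+\in L^1$, (C) gives
$$
\widetilde v(\tau,w)=\tau^{-1}e^{i\re w^2/\tau}\big(\Sc p(iw/\tau)+o(1)\big)
$$
uniformly in $w$. For $w=x/\lambda$ this reads
$$
v(\lambda\tau,x)=\frac1{\lambda\tau}\,e^{i\re x^2/(\lambda\tau)}\Big(\Sc p\Big(\frac{ix}{\lambda\tau}\Big)+o(1)\Big).
$$
As $\tau\to\infty$ we have $\lambda\tau\to T$, and (\ref{flow}) follows. $\blacksquare$

\medskip
The function $\Theta=e^{f/\ep}$ solves $\ep\db\Theta=q\ov\Theta$ exactly when
\begin{equation}\label{phase}
\db f=q\,e^{-2i\,\im f/\ep}.
\end{equation}
The next statement is proved in Section 6.

\begin{proposition}\label{Pex}
Let $B$ be a disc, $q\in L^2(B)$, $\ep>0$, and let $P(z)$ be a polynomial. Equation (\ref{phase}) has a unique solution of the form $f=P+\Ca w$ with $w\in L^2(B)$. The map $q\mapsto w$ is continuous in $L^2(B)$.
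\end{proposition}

We denote this solution by $f[q,P,\ep]$. Note that $|w|=|q|$. For any $f=P+\Ca w$ with $w\in L^2(B_R)$ we write
$$
f=P+\sum_{j\ge1}m_jz^{-j}\quad(|z|>R),\qquad m_j=\frac1\pi\int z^{j-1}w\,dz.
$$

\begin{proposition}\label{Ptrace}
Let $p\in C_0^\infty(B_R)$, $s=\Sc p$, $c\in\C$ and $f=f[p,kz+c,1]$. Then
\begin{equation}\label{ef}
e^f=e^c\Psi+e^{\ov c}\Phi,\qquad|\Phi|<|\Psi|,\qquad|\Phi/\Psi|\le R/|z|\quad\mbox{for }|z|>R.
\end{equation}
The coefficients of $\log(e^{-kz}\Psi)=\sum_{j\ge1}c_j(k)z^{-j}$ satisfy $|m_j-c_j|\le\pi R^j$ and
\begin{equation}\label{trace}
c_1=\Ca(|s|^2),\qquad\db_kc_2=-\ov s\,\partial_ks,\qquad\db_kc_3=\ov s\,\partial_k^2s-|s|^2\Be(|s|^2).
\end{equation}
Moreover $\Sc\ov p(-k)=\ov{\Sc p(k)}$.
\end{proposition}

\noindent{\bf Proof.} Both sides of the equality in (\ref{ef}) solve $\db\Theta=p\ov\Theta$ and are equal to $e^{kz}(e^c+O(1/z))$. They coincide by (D). So the right-hand side has no zeros for any $c$, that is, $|\Phi|\ne|\Psi|$ everywhere. The behaviour at infinity gives $|\Phi|<|\Psi|$.

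The quotient $\Gamma=\Phi/\Psi=\sum_{j\ge1}\Gamma_jz^{-j}$ is holomorphic for $|z|>R$, and the Schwarz lemma completes (\ref{ef}). The function $\sum(m_j-c_j)z^{-j}=\log(1+e^{\ov c-c}\Gamma)$ has imaginary part bounded by $\pi/2$. This gives the bound for its coefficients.

By (\ref{dk}),
$$
\db_kc_j=\ov s\,\Gamma_j,\qquad\partial_k\Gamma=s-\Gamma\Big(z+\sum_j\partial_kc_j\,z^{-j}\Big).
$$
Comparing powers of $z$ we find $\Gamma_1=s$, $\Gamma_2=-\partial_ks$ and $\Gamma_3=\partial_k^2s-s\,\partial_kc_1$. For $c=0$ we have $c_1=m_1-s$, which tends to zero as $k\to\infty$ by Proposition \ref{Plarge} in Section 6. Hence $c_1=\Ca(|s|^2)$, and (\ref{trace}) follows.

Finally let $(\Psi',\Phi')$ correspond to $(\ov p,-k)$. The functions $\db(\Phi\Psi')$ and $\partial(\ov\Psi\,\ov{\Phi'})$ are both equal to $p\ov\Psi\Psi'+\ov p\,\Phi\ov{\Phi'}$. Their integrals are $\pi\Sc p(k)$ and $\pi\ov{\Sc\ov p(-k)}$. $\blacksquare$

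\medskip
\noindent{\bf Definition 1.} {\it Let $B$ be a disc of radius $r$ and $q\in L^2_{loc}$. The nonlinear periodogram of $q$ on $B$ is
$$
\nu[q,B,\ep](k)=|B|^{-1}\,|\Sc(\ep^{-1}q1_B)(k/\ep)|^2 .
$$
We also set $b[q,B,\ep](a)=\langle\db f[q1_B,az,\ep]\rangle_B$ for $a\in\C$.}
\medskip

By (B) the periodogram has integral $\langle|q|^2\rangle_B$. The proof of Proposition \ref{Ptrace} gives $|m_1-c_1|\le\pi r$ for a disc of radius $r$ with any centre. After rescaling this becomes
\begin{equation}\label{per}
\Big|\,b[q,B,\ep](a)-\int\frac{\nu[q,B,\ep](k)}{a-k}\,dk\Big|\le\frac{\pi\ep}r\quad\mbox{for a.e. }a.
\end{equation}
The passage from smooth $q$ to $q\in L^2(B)$ uses (B) and Proposition \ref{Pex}.

We will combine (\ref{per}) with the following remark. Let $\mu_n\ge0$ be measures with bounded masses, and suppose that $\Ca\mu_n\to g$ in distributions. Then $\mu_n\to\mu=\db g$ vaguely. Also $g=\Ca\mu$, since the Cauchy transform of a test function is continuous and vanishes at infinity.

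\section{The Jacobian estimate and dispersion laws}

\begin{proposition}\label{Pkey}
Let $U\subset\C$ be open, $q\in L^2(U)$ and $f,g\in H^1(U)$. Suppose that $g$ solves (\ref{phase}), and put $\eta=|\db f-qe^{-2i\,\im f/\ep}|$. Then for $0\le\chi\in C_0^1(U)$ and $0<\delta\le1$,
$$
\int\chi\,J(df-dg)\ge-C\int\chi\Big(\delta|q|^2+\frac{\eta^2}\delta\Big)-C\ep\int|\nabla\chi|\,|df-dg|,
$$
where $C$ is an absolute constant.
\end{proposition}

\noindent{\bf Proof.} Write $h=f-g=\alpha+i\beta$. Then $|\db h|\le2|q|\,|\sin(\beta/\ep)|+\eta$. Let $\sigma$ be the $\pi$-periodic function that equals $\frac\pi\delta(1-|y|/\delta)_+$ for $|y|\le\pi/2$. Since $J(dh)\ge-|\db h|^2$, we have
\begin{equation}\label{k1}
\sigma(\beta/\ep)J(dh)\ge-\frac\pi\delta\,(8\delta^2|q|^2+2\eta^2).
\end{equation}
The mean of $\sigma$ is one, so $\sigma-1=\theta'$ with $|\theta|\le\pi$. Integration by parts gives
\begin{equation}\label{k2}
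\int\chi\,(\sigma(\beta/\ep)-1)J(dh)=\ep\int\chi\det\big(\nabla\alpha,\nabla[\theta(\beta/\ep)]\big)
=-\ep\int\theta(\beta/\ep)\det(\nabla\alpha,\nabla\chi).
\end{equation}
The claim follows from (\ref{k1}) and (\ref{k2}). $\blacksquare$

\medskip
The next two statements are forms of the classical area theorem.

\begin{proposition}\label{Parea}
Let $B$ be a disc, $w\in L^2(B)$, $f=az+\Ca w$ and $b=\langle w\rangle_B$. Then $\langle df\rangle_B=(a,b)$, and for all $X\in\C^2$
$$
\langle J(df-X)\rangle_B\le|a-X_1|^2-|b-X_2|^2 .
$$
\end{proposition}

\noindent{\bf Proof.} Put $v=w-b1_B$. On $B$ we have $df=(a,b)+(\Be v,v)$. The last vector has mean zero by (\ref{mean}), and $\int_B|\Be v|^2\le\int_B|v|^2$. $\blacksquare$

\begin{proposition}\label{Puniq}
Let $H(z,a)$ be $1$-Lipschitz in $a$. Let $f=P+\Ca w$ and $\widetilde f=\widetilde P+\Ca\widetilde w$, with $w,\widetilde w\in L^2(B_R)$, both solve
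\begin{equation}\label{Bel}
\db f=H(z,\partial f)
\end{equation}
in $B_R$. If $P-\widetilde P=cz+\mbox{const}$, then $|m_j-\widetilde m_j|\le|c|R^{j+1}$ for all $j$. In particular $P$ determines $f$ outside $B_R$.
\end{proposition}

\noindent{\bf Proof.} The function $v=w-\widetilde w$ satisfies $|v|\le|c+\Be v|$ in $B_R$. By (\ref{mean}), $\int|v|^2\le\pi R^2|c|^2+\int_{B_R}|\Be v|^2$. Since $\Be$ is unitary,
$$
\pi\sum_jj\,|m_j-\widetilde m_j|^2R^{-2j}=\int_{|z|>R}|\Be v|^2\le\pi R^2|c|^2.\qquad\blacksquare
$$

Now let $\ep_n\to0$ and let $(q_n)$ be bounded in $L^2(\C)$.

\medskip
\noindent{\bf Definition 2.} {\it A limit phase on an open set $U$ is a weak $H^1(U)$ limit, along a subsequence, of solutions $f_n$ of (\ref{phase}) in $U$ with $q=q_n$, $\ep=\ep_n$. A function $H(z,a)$ is a dispersion law of $(q_n)$ if it is measurable in $z$ and $1$-Lipschitz in $a$, if $\sup_a|H(\cdot,a)|\in L^2$, and if every limit phase solves (\ref{Bel}) almost everywhere.}

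\begin{corollary}\label{Cmon}
If $f$ and $g$ are limit phases on $U$ along the same subsequence, then $J(df-dg)\ge0$ a.e. in $U$.
\end{corollary}

\noindent{\bf Proof.} Apply Proposition \ref{Pkey} with $\eta=0$. Let $n\to\infty$, using the weak continuity of the Jacobian, and then let $\delta\to0$. $\blacksquare$

\begin{theorem}\label{Tlaw}
(a) Some subsequence of $(q_n)$ has a dispersion law.\\
(b) If $(q_n)$ has a dispersion law $H$, then for a.e. $z$
\begin{equation}\label{Hnu}
H(z,a)=\int\frac{\nu(z,k)}{a-k}\,dk,\qquad\nu(z,\cdot)=\lim_{r\to0}\lim_{n\to\infty}\nu[q_n,z+B_r,\ep_n].
\end{equation}
The limits are vague, and $0\le\nu\le1/\pi$. In particular $H$ is unique.
\end{theorem}

We call $\nu$ the local spectrum of $(q_n)$.

\medskip
\noindent{\bf Proof.} (a) Let $B$ run over the discs with rational centre and radius, and let $a$ run over $\mathbb Q+i\mathbb Q$. Pass to a subsequence such that $|q_n|\rightharpoonup A$ in $L^2$ and, for all $B$ and $a$,
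$$
f[q_n1_B,az,\ep_n]\rightharpoonup g_{B,a}=az+\Ca w_{B,a}\quad\mbox{in }H^1_{loc}.
$$
Then $|w_{B,a}|\le A1_B$, and $g_{B,a}$ is a limit phase on $B$. Put $b_B(a)=\langle w_{B,a}\rangle_B$. Corollary \ref{Cmon} and Proposition \ref{Parea}, applied to $g_{B,a}-g_{B,a'}$, show that $b_B$ is $1$-Lipschitz.

For $z$ in a dyadic square of side $2^{-l}$, let $B^l(z)$ be the concentric disc of radius $2^{-l}$, and put $H_l(z,a)=b_{B^l(z)}(a)$. These functions are bounded by a constant times the maximal function of $A$. So along a subsequence of $l$ we have $H_l(\cdot,a)\rightharpoonup H(\cdot,a)$ in $L^2$ for all rational $a$. The limit obeys the same bound and is $1$-Lipschitz in $a$. We extend it to all $a$ by continuity.

Let $f$ be a limit phase on $U$, and let $z\in U$ be an $L^2$ Lebesgue point of $df$ and $A$. For $B=B^l(z)$ the means $\langle|dg_{B,a}|^2\rangle_B\le|a|^2+2\langle A^2\rangle_B$ are bounded in $l$. By Corollary \ref{Cmon} and Proposition \ref{Parea}, as $l\to\infty$,
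\begin{align*}
0\le\langle J(df-dg_{B,a})\rangle_B&=\langle J(df(z)-dg_{B,a})\rangle_B+o(1)\\
&\le|\partial f(z)-a|^2-|\db f(z)-H_l(z,a)|^2+o(1).
\end{align*}
Hence $(|\db f-H_l(\cdot,a)|-|\partial f-a|)_+\to0$ a.e., and in $L^2(U)$ by dominated convergence. This expression is convex in $H_l$, so $|\db f-H(z,a)|\le|\partial f-a|$ a.e. Letting the rational $a$ tend to $\partial f(z)$ we obtain (\ref{Bel}).

(b) Let $B$ be any disc and $a\in\C$. Every weak limit point $g=az+\Ca w$ of $f[q_n1_B,az,\ep_n]$ solves (\ref{Bel}) in $B$. By Proposition \ref{Puniq}, translated to $B$, the mean $b_B(a)=\langle w\rangle_B$ does not depend on the limit point and is $1$-Lipschitz in $a$. So $b[q_n,B,\ep_n]\to b_B$ pointwise and boundedly. By (\ref{per}) the periodograms converge vaguely to a measure $\nu_B\ge0$ with $b_B=\pi\Ca\nu_B$.

Fix a rational $a$, and let $z$ be an $L^2$ Lebesgue point of $H(\cdot,a)$ and of $\sup_{a'}|H(\cdot,a')|$. Put $B=z+B_r$ and $\phi=|H(\cdot,a)-H(z,a)|$. In $B$ we have $|\db g-H(z,a)|\le|\partial g-a|+\phi$, and $\langle|\partial g-a|^2\rangle_B$ stays bounded as $r\to0$. Proposition \ref{Parea} with $X=(a,H(z,a))$ gives
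$$
|b_B(a)-H(z,a)|^2\le\langle2\phi\,|\partial g-a|+\phi^2\rangle_B\to0.
$$
Thus $b_{z+B_r}\to H(z,\cdot)$ locally uniformly, for a.e. $z$.

If $\mu$ is a vague limit point of $|q_n|^2$, then the mass of $\nu_B$ is at most $\mu(\ov B)/|B|$. For a.e. $z$ this stays bounded as $r\to0$. The remark after (\ref{per}) now gives (\ref{Hnu}), with $\pi\nu=\db_aH$. Since $H$ is $1$-Lipschitz in $a$, we have $\nu\le1/\pi$. $\blacksquare$

\section{The limit at positive times}

Consider the densities
$$
I_1=|q^\ep|^2,\qquad I_2=\ep\,\ov{q^\ep}\,\partial q^\ep,\qquad I_3=\ep^2\,\ov{q^\ep}\,\partial^2q^\ep-|q^\ep|^2\Be(|q^\ep|^2).
$$
The integral of $I_1$ is the mass, the integral of $I_2$ contains both components of the momentum, and $-\re\int I_3$ is the Hamiltonian. We put
$$
P_{t,x}(z)=-\frac{i(z-x)^2}{2t}.
$$

\begin{theorem}\label{Tprop}
Let the data $q^{\ep_n}(0)=q_n$ be bounded in $L^2(B_R)$ and have a dispersion law $H$. Let $t>0$. For each $x\in\C$ equation (\ref{Bel}) has a solution $f_{t,x}=P_{t,x}+\Ca w_{t,x}$ in $B_R$, with $w_{t,x}\in L^2(B_R)$. Its values for $|z|>R$, and the functions
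$$
\rho_j(t,x)=\frac1\pi\Big(\frac it\Big)^j\,\db_x\int(x-z)^{j-1}w_{t,x}(z)\,dz,\qquad j=1,2,3,
$$
depend only on $H$. Moreover:\\
(a) $I_1(t)\to\rho_1(t,\cdot)$ vaguely, and $0\le\rho_1\le R^2/t^2$.\\
(b) If $q_n\in C_0^\infty(B_R)$, then $I_2(t)\to\rho_2(t,\cdot)$ and $I_3(t)\to\rho_3(t,\cdot)$ in distributions.\\
(c) If in addition $\|q_n\|_{L^4}+\ep_n^2\|q_n\|_{H^2}$ is bounded, then $\int\rho_1(t,x)\,dx=\lim\|q_n\|^2_{L^2}$.\\
(d) No smoothness is assumed in this part. Let $H_t$ and $\nu_t$ be the dispersion law and the local spectrum of any subsequence of $q^{\ep_n}(t)$. Then for a.e. $x$
\begin{equation}\label{dual}
H_t\big(x,-\partial_xf_{t,x}(z)\big)=-\db_xf_{t,x}(z)\quad\mbox{for all }|z|>R.
\end{equation}
The function $\nu_t(x,\cdot)$ is supported in $\{|k-ix/t|\le3R/t\}$, and all its moments $\int k^j\nu_t(x,k)\,dk$, $j\ge0$, are determined by $H$.
\end{theorem}

\noindent{\bf Remark 1.} {\it The integrals $\int k^j|\Sc u|^2dk$ are the conserved quantities of the Davey--Stewartson hierarchy, and part (d) determines their local counterparts. We do not prove that the whole function $\nu_t(x,\cdot)$ is independent of the subsequence, and we do not derive a kinetic equation for it. The limit is described by a solution formula instead.}

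\medskip
\noindent{\bf Proof of Theorem \ref{Tprop}.} We write $\ep=\ep_n$ and $f^\ep_{t,x}=f[q_n,P_{t,x},\ep]$, with Laurent coefficients $m_j^\ep(t,x)$. Since $|\db f^\ep_{t,x}|=|q_n|$, this sequence has weak limit points in $H^1_{loc}$. Each of them has the required form and solves (\ref{Bel}). By Proposition \ref{Puniq} all such solutions have the same coefficients $m_j(t,x)$. Therefore
\begin{equation}\label{conv}
m_j^\ep(t,x)\to m_j(t,x),\qquad f^\ep_{t,x}(z)\to f_{t,x}(z)\quad(|z|>R),
\end{equation}
pointwise and locally boundedly in $x$. Proposition \ref{Puniq} also gives
\begin{equation}\label{Lip}
|m_j(t,x)-m_j(t,x')|\le t^{-1}R^{j+1}|x-x'|.
\end{equation}

Suppose for the moment that $q_n\in C_0^\infty(B_R)$. Let $p$ be as in (\ref{flow}), and put $s=\Sc p$, $k=ix/(\ep t)$ and $c=-ix^2/(2\ep t)$. Substitution in (\ref{phase}) shows that
\begin{equation}\label{subst}
f^\ep_{t,x}=-\frac{iz^2}{2t}+\ep f[p,kz+c,1].
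\end{equation}
By Proposition \ref{Ptrace},
\begin{equation}\label{close}
|m_j^\ep(t,x)-\ep c_j(k)|\le\pi\ep R^j.
\end{equation}
Under the change of variables $x\mapsto k$ we have $\db_k=i\ep t\,\db_x$ and $\Be_x=-\Be_k$. In (\ref{flow}) the operator $\ep\partial_x$ acts on $s$ as $\frac it(x+\partial_k)$. Hence (\ref{trace}) yields
\begin{align*}
I_1&=\tfrac it\,\db_x(\ep c_1),\\
I_2&=\big(\tfrac it\big)^2\db_x\big(\ep(xc_1-c_2)\big),\\
I_3&=\big(\tfrac it\big)^3\db_x\big(\ep(x^2c_1-2xc_2+c_3)\big)+\tfrac{i\ep}tI_1.
\end{align*}
Together with (\ref{conv}) and (\ref{close}) this proves (b).

For every test function $\varphi$ we also obtain
$$
\Big|\int\varphi\,I_1\,dx+\frac it\int m_1^\ep\,\db\varphi\,dx\Big|\le\frac{\pi\ep R}t\,\|\db\varphi\|_{L^1}.
$$
By (B) and Proposition \ref{Pex} this inequality extends to all data in $L^2(B_R)$. As $I_1\ge0$ is bounded in $L^1$, (\ref{conv}) gives the convergence in (a). The bound for $\rho_1$ follows from (\ref{Lip}).

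To prove (c), apply Proposition \ref{Plarge} to the potential $e^{i\re z^2/(\ep t)}q_n$ with $a=ix/t$. It gives
$$
\Big|\frac{i\pi x}t\,m_1^\ep(t,x)-\|q_n\|_{L^2}^2\Big|\le\frac K{|x|},
$$
where $K$ is independent of $n$ and $x$. By (\ref{conv}), $\|q_n\|^2_{L^2}$ converges and the same bound holds for $m_1$. By Green's formula, $\int_{B_r}\rho_1\,dx$ is the mean of $i\pi xm_1/t$ over the circle $|x|=r$. Let $r\to\infty$.

We turn to (d). Fix $z$ with $|z|>R$, and first let $q_n$ be smooth. Put
$$
g^\ep(x)=-\frac{ix^2}{2t}+\frac{ixz}t+\ep\Big(\log(e^{-kz}\Psi)+\log\big(1+\ov\Phi/\Psi\big)+\frac{i\pi}4\Big).
$$
By (\ref{dk}) the function $\Theta=\Psi+\ov\Phi$ solves $\db_k\Theta=\ov s\,\ov\Theta$. In view of (\ref{flow}) this means that
\begin{equation}\label{geq}
\db_xg^\ep=\ov{q^\ep(t,x)}\;e^{-2i\,\im g^\ep/\ep}.
\end{equation}
By (\ref{ef}) and (\ref{subst}),
\begin{equation}\label{gclose}
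|g^\ep(x)-f^\ep_{t,x}(z)-iz^2/(2t)|\le C\ep,
\end{equation}
where $C$ depends only on $R/|z|$. Thus $g^\ep$ is locally bounded and $\db_xg^\ep$ is bounded in $L^2$, so $g^\ep$ is bounded in $H^1_{loc}$. These bounds involve only the $L^2$ norm of the data. Hence, by approximation at fixed $\ep$, a function $g^\ep$ satisfying (\ref{geq}) and (\ref{gclose}) exists for all data in $L^2(B_R)$.

It follows that $x\mapsto f_{t,x}(z)+iz^2/(2t)$ is a limit phase of $\ov{q^{\ep_n}(t)}$ on every disc, along every subsequence. Pass to a further subsequence on which this conjugate sequence has a dispersion law. By Theorem \ref{Tlaw}(b) and the last assertion of Proposition \ref{Ptrace}, that law is $-H_t(x,-a)$. This proves (\ref{dual}) for each $z$ and a.e. $x$. By (\ref{Lip}), for a.e. $x$ the Laurent series can be differentiated in $x$ term by term. Both sides of (\ref{dual}) are then continuous in $z$, so the exceptional set can be chosen independent of $z$.

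For such $x$ we have
$$
-\partial_xf_{t,x}(z)=\frac it\big(x-z+\psi(z)\big),
$$
where $\psi$ is holomorphic and $|\psi(z)|\le R$ for $|z|\ge2R$. By the argument principle, every $a$ with $|a-ix/t|>3R/t$ is attained at exactly one point $z$ with $|z|>2R$, and $z$ depends holomorphically on $a$. By (\ref{dual}), $H_t(x,a)$ is holomorphic for these $a$ and is determined by $H$. So $\nu_t=\pi^{-1}\db_aH_t$ vanishes there. By (\ref{Hnu}) its moments are the Laurent coefficients of $H_t(x,\cdot)$ at infinity. $\blacksquare$

\section{Hydrodynamic limit for ergodic data}

For a function $F$ on $\Omega$ we write $F^\ep(z)=F(T_{z/\ep}\omega)$, and $\|F\|$ denotes its norm in $L^2(\Omega)$. We use the ergodic theorem in the following form (see \cite[Section 7.1]{JKO}). If $F\in L^r(\Omega)$ with $r=1$ or $2$, then almost surely $F^\ep\rightharpoonup\E F$ in $L^r_{loc}(\C)$.

\begin{theorem}\label{Tspec}
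Let $Q\in L^2(\Omega)$. There is a deterministic function $\nu_Q$, with $0\le\nu_Q\le1/\pi$ and $\int\nu_Q\le\|Q\|^2$, such that almost surely $\nu[Q^\ep,B_1,\ep]\to\nu_Q$ vaguely as $\ep\to0$. The functions $H_Q(a)=\int\frac{\nu_Q(k)}{a-k}dk$ satisfy
\begin{equation}\label{stab}
|H_Q(a)-H_{Q'}(a')|^2\le|a-a'|^2+C\big(\delta\|Q\|^2+\delta^{-1}\|Q-Q'\|^2\big),\qquad0<\delta\le1.
\end{equation}
\end{theorem}

We call $\nu_Q$ the nonlinear power spectrum of $Q$.

\medskip
\noindent{\bf Definition 3.} {\it A measurable function $Q(z,\omega)$ on $B_R\times\Omega$ is admissible if for each $\gamma>0$ there are a finite partition of $B_R$ into Borel sets $K_l$ and functions $Q_l,Z\in L^2(\Omega)$ such that $\|Z\|\le\gamma$ and $|Q(z,\omega)-Q_l(\omega)|\le Z(\omega)$ for $z\in K_l$.}
\medskip

For instance, $Q$ is admissible if it is continuous in $z\in\ov{B_R}$ and $\E\sup_z|Q|^2<\infty$. Finitely many such fields may also be joined along arbitrary interfaces.

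\begin{theorem}\label{Tmain}
Let $Q$ be admissible, and put
$$
H(z,a)=1_{B_R}(z)\int\frac{\nu_{Q(z,\cdot)}(k)}{a-k}\,dk.
$$
For almost every $\omega$ the data (\ref{data}) have the dispersion law $H$ along every sequence $\ep_n\to0$. Consequently, almost surely and for all $t>0$, Theorem \ref{Tprop} applies as $\ep\to0$, and its limits are deterministic. In particular
$$
\lim_{\ep\to0}\int\varphi(x)\,|q^\ep(t,x)|^2dx=\int\varphi(x)\,\rho_1(t,x)\,dx
$$
for every continuous $\varphi$ with compact support.
\end{theorem}

\noindent{\bf Example 1.} Let $W$ be white noise on $\C$ and $K\in C_0^\infty(B_R\times\C)$. The Gaussian data $q^\ep(0,z)=\int K(z,y-z/\ep)\,W(dy)$ are admissible. By the ergodic theorem they also satisfy the assumptions of parts (b) and (c) of Theorem \ref{Tprop}. Poisson fields and modulated quasi-periodic fields give further examples.

\medskip
\noindent{\bf Example 2.} Let $Q\equiv A>0$, $|a|>A$ and $b=A^2/a$. The function $\Theta=e^{az+b\ov z}+(A/\ov a)e^{\ov a\ov z+\ov bz}$ solves $\db\Theta=A\ov\Theta$, and $\ep\log\Theta(z/\ep)\rightharpoonup az+b\ov z$. So $H_Q(a)=A^2/a$ for $|a|>A$. Hence $\nu_Q$ has mass $A^2$ and is supported in $\ov{B_A}$, and the bound $\nu_Q\le1/\pi$ forces $\nu_Q=\pi^{-1}1_{B_A}$. The classical power spectrum of this field is a point mass at $0$.

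\medskip
Both theorems rest on the following inequality.

\begin{proposition}\label{Phom}
Let $Q\in L^2(\Omega)$ and $a\in\C$. Let $b$ be a limit point of $\E\,b[Q^\ep,B_1,\ep](a)$ as $\ep\to0$. For almost every $\omega$ the following holds. If $\ep_n\to0$, $f_n\rightharpoonup f$ in $H^1(U)$ and $\eta_n=|\db f_n-Q^{\ep_n}e^{-2i\,\im f_n/\ep_n}|$, then for $0\le\chi\in C_0^\infty(U)$ and $0<\delta\le1$
\begin{equation}\label{hom}
\int\chi\,J\big(df-(a,b)\big)\ge-C\Big(\delta\|Q\|^2\int\chi+\frac1\delta\limsup_{n\to\infty}\int\chi\,\eta_n^2\Big).
\end{equation}
\end{proposition}

\noindent{\bf Proof.} {\it Step 1: comparison fields.} Let $g_L(y,\omega)=f[Q^11_{B_L},ay,1](y)$. By Proposition \ref{Pex}, $dg_L$ has a jointly measurable version. By scaling,
$$
b_L:=\langle\db g_L\rangle_{B_L}=b[Q^{1/L},B_1,1/L](a).
$$
Let $L$ run through a sequence tending to infinity along which $\E b_L\to b$. Note that $\E\langle|dg_L|^2\rangle_{B_L}\le|a|^2+2\|Q\|^2$.

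By cutting off in a boundary layer of width $\sqrt L$, choose $0\le\kappa_L\in C_0^\infty(B_L)$ with
$$
\int\kappa_L=1,\qquad|B_L|\sup\kappa_L\to1,\qquad|B_L|\sup|\nabla\kappa_L|\to0.
$$
Then $\langle(|B_L|\kappa_L-1)^2\rangle_{B_L}\to0$.

For a function $F(y,\omega)$ put $[F](\omega)=\int F(y,T_{-y}\omega)\,dy$. We have
\begin{equation}\label{br}
\E[F]=\E\int F(y,\omega)\,dy,\qquad[F](T_y\omega)=\int F(y-\xi,T_\xi\omega)\,d\xi.
\end{equation}
Define
$$
V_L=[\kappa_L\,dg_L],\qquad j_L=[\kappa_LJ(dg_L)],\qquad e_L=[\,|\nabla\kappa_L|\,|dg_L|\,].
$$
By the Cauchy--Schwarz inequality, $\|V_L\|$ is bounded and $\|e_L\|\to0$. Proposition \ref{Parea} gives $\E V_L\to(a,b)$. Since $|\db g_L|=|Q^1|$ on $B_L$, it also gives
\begin{equation}\label{jL}
\E j_L\le(1+o(1))\,\E\langle|\partial g_L|^2\rangle_{B_L}-\|Q\|^2\le|a|^2-\E|b_L|^2+o(1)\le|a|^2-|b|^2+o(1).
\end{equation}

Passing to a subsequence, we may assume that $V_L\rightharpoonup V$ in $L^2(\Omega)$. Then $\E V=(a,b)$. By (\ref{br}) the realizations $y\mapsto V_L(T_y\omega)$ satisfy $|\db V_{L,1}-\partial V_{L,2}|\le e_L(T_y\omega)$. Hence for each test function $\varphi$
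$$
\int\big(V_{L,1}(T_y\omega)\,\db\varphi-V_{L,2}(T_y\omega)\,\partial\varphi\big)dy\to0\quad\mbox{in }L^2(\Omega).
$$
This expression is a bounded linear function of $V_L$, so it vanishes for $V$. Thus almost every realization of $V$ is curl free. By the ergodic theorem, almost surely $V^\ep=dG_\ep$ with $G_\ep\rightharpoonup az+b\ov z$ in $H^1_{loc}$.

By Mazur's lemma there are finite convex combinations $W_N$ of the fields $V_L$, $L\ge N$, such that $\|W_N-V\|\to0$. We fix $\omega$ for which the ergodic theorem holds for the countably many functions $|Q|^2$, $V$, $j_L$, $e_L$, $[\kappa_L|dg_L|]$ and $|W_N-V|^2$. This choice does not depend on $\ep_n$, $f_n$, $\chi$ or $\delta$.

{\it Step 2: averaging the Jacobian estimate.} Write $\ep=\ep_n$. For a.e. $\xi\in\C$ the function $\ep g_L(z/\ep-\xi,T_\xi\omega)$ solves (\ref{phase}) with $q=Q^\ep$ in the disc $\ep(\xi+B_L)$. We compare it with $f_n$ by Proposition \ref{Pkey}, using the test function $\chi(z)\kappa_L(z/\ep-\xi)$. Then we integrate in $\xi$. By (\ref{br}),
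\begin{align*}
\int\chi\big(J(df_n)-2J(df_n,V_L^\ep)+j_L^\ep\big)\ge{}&-C\int\chi\big(\delta|Q^\ep|^2+\delta^{-1}\eta_n^2\big)\\
&-C\int\chi\big(\|\nabla\kappa_L\|_{L^1}|df_n|+e_L^\ep\big)\\
&-C\ep\int|\nabla\chi|\big(|df_n|+[\kappa_L|dg_L|]^\ep\big).
\end{align*}
Denote the right-hand side of (\ref{hom}) by $-\mathcal E$. Letting $n\to\infty$ and using (\ref{jL}), we obtain
$$
\limsup_{n\to\infty}\,2\int\chi\,J(df_n,V_L^{\ep_n})\le\int\chi\big(J(df)+|a|^2-|b|^2\big)+\mathcal E+o(1)\quad\mbox{as }L\to\infty.
$$
The left-hand side is convex in $V_L$. So the inequality also holds for $W_N$, with an error that tends to zero as $N\to\infty$. Furthermore,
$$
\limsup_{n\to\infty}\Big|\int\chi\,J\big(df_n,(W_N-V)^{\ep_n}\big)\Big|\le C_\chi\,\|W_N-V\|\,\sup_n\|df_n\|_{L^2(U)}.
$$
Therefore the inequality holds for $V$ without the term $o(1)$. Since $V^{\ep_n}=dG_{\ep_n}$, the weak continuity of the Jacobian shows that its left-hand side is then $2\int\chi J(df,(a,b))$. This is (\ref{hom}). $\blacksquare$

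\medskip
\noindent{\bf Proof of Theorem \ref{Tspec}.} We have $|\E\,b[Q^\ep,B_1,\ep](a)|\le\|Q\|$, so a limit point $b$ exists. Let $Q'\in L^2(\Omega)$. Take $\omega$ as in Proposition \ref{Phom}, such that the ergodic theorem also holds for $|Q'|^2$ and $|Q-Q'|^2$.

Let $a'\in\C$, and let $b'$ be a limit point of $b[Q'^\ep,B_1,\ep](a')$, which is bounded as $\ep\to0$. Along a suitable sequence,
$$
f[Q'^{\ep_n}1_{B_1},a'z,\ep_n]\rightharpoonup f=a'z+\Ca w,\qquad\langle w\rangle_{B_1}=b'.
$$
We apply (\ref{hom}) with $\eta_n=|Q-Q'|^{\ep_n}$ and let $\chi$ increase to $1_{B_1}$. By Proposition \ref{Parea},
\begin{equation}\label{bb}
|b'-b|^2\le|a'-a|^2+C\big(\delta\|Q\|^2+\delta^{-1}\|Q-Q'\|^2\big).
\end{equation}
Take $Q'=Q$ and $a'=a$, and let $\delta\to0$. We see that $b[Q^\ep,B_1,\ep](a)\to b$ almost surely. So $b$ is unique, and we call it $H_Q(a)$. Now (\ref{bb}) gives (\ref{stab}). In particular $H_Q$ is $1$-Lipschitz.

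Next use (\ref{bb}) with $Q'=Q$, all rational $a$ and arbitrary $a'$. It shows that almost surely $b[Q^\ep,B_1,\ep]\to H_Q$ everywhere, and the convergence is bounded. The masses of the periodograms tend to $\|Q\|^2$. By (\ref{per}) and the remark after it, the periodograms converge vaguely to $\nu_Q=\pi^{-1}\db H_Q$, and $H_Q=\pi\Ca\nu_Q$. The bounds for $\nu_Q$ follow. $\blacksquare$

\medskip
\noindent{\bf Proof of Theorem \ref{Tmain}.} For each $\gamma\in\{1,\frac12,\frac13,\dots\}$ choose nonempty sets $K_l$ and functions $Q_l$, $Z$ as in Definition 3. Put $Z_*=Z+\sum_l|Q_l|$. Then $|Q(z,\omega)|\le Z_*(\omega)$, so the data are almost surely bounded in $L^2(B_R)$ as $\ep\to0$.

Below, $C_1$ denotes constants that depend only on $\sup_z\|Q(z,\cdot)\|$. By (\ref{stab}) with $\delta=\gamma$,
\begin{equation}\label{step}
|H(z,a)-H_{Q_l}(a)|^2\le C_1\gamma\quad\mbox{for }z\in K_l.
\end{equation}
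Thus $H$ is measurable in $z$. It is also bounded and $1$-Lipschitz in $a$.

Fix $\omega$ such that, for all these $\gamma$, Proposition \ref{Phom} holds for every $Q_l$ and every rational $a$, and the ergodic theorem holds for $Z^2$ and $Z_*^2$. Let $f$ be a limit phase on $U$. Outside $B_R$ we have $\db f=0$, so we may assume $U\subset B_R$.

Apply (\ref{hom}) to $Q_l$. Here $\eta_n\le Z^{\ep_n}$ on $K_l$, and $\eta_n\le2Z_*^{\ep_n}$ elsewhere. Hence
$$
\limsup_{n\to\infty}\int\chi\,\eta_n^2\le\gamma^2\int_{K_l}\chi+4\|Z_*\|^2\int_{U\setminus K_l}\chi.
$$
Since $\chi$ is arbitrary, the choice $\delta=\gamma$ gives
$$
|\db f-H_{Q_l}(a)|^2\le|\partial f-a|^2+C_1\gamma\quad\mbox{a.e. in }U\cap K_l.
$$
We combine this with (\ref{step}) and let $\gamma\to0$. For a.e. $z\in U$ and all rational $a$ we obtain $|\db f-H(z,a)|\le|\partial f-a|$. Letting $a\to\partial f(z)$ gives (\ref{Bel}).

So $H$ is the dispersion law of the data along every sequence $\ep_n\to0$. The remaining assertions follow from Theorem \ref{Tprop}. $\blacksquare$

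\section{Appendix}

We prove the two facts about (\ref{phase}) that were postponed.

\medskip
\noindent{\bf Proof of Proposition \ref{Pex}.} The map $w\mapsto q\exp(-2i\,\im(P+\Ca w)/\ep)$ sends the closed convex set $\{|w|\le|q|\}\subset L^2(B)$ into itself. If $w_n\rightharpoonup w$, then $\Ca w_n\to\Ca w$ in $L^2(B)$, so the images converge in $L^2(B)$ by dominated convergence. Schauder's theorem gives a fixed point.

The difference $h$ of two solutions lies in $H^1_{loc}$ and is $O(1/z)$ at infinity, so $h\in L^4(\C)$. It satisfies $|\db h|\le2\ep^{-1}|q|\,|h|$. Hence $h=0$ by (D).

Let $q_n\to q$ in $L^2(B)$. The same compactness argument shows that every weakly convergent subsequence of the corresponding $w_n$ converges strongly to a fixed point for $q$. Uniqueness now gives continuity. $\blacksquare$

\begin{proposition}\label{Plarge}
Let $p\in C_0^\infty(B_R)$, $a\ne0$, $c\in\C$ and $w=\db f[p,az+c,\ep]$. Then
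$$
\Big|a\int w-\|p\|_{L^2}^2\Big|\le\frac K{|a|},
$$
where $K$ depends only on $R$ and on an upper bound for $\|p\|_{L^4}+\|\ep\partial p\|_{L^2}+\|\ep^2\partial^2p\|_{L^2}$.
\end{proposition}

\noindent{\bf Proof.} The function $f=f[p,az+c,\ep]$ is smooth by elliptic regularity. Put $E=e^{-2i\,\im f/\ep}$, so that $w=pE$. Then
\begin{equation}\label{E}
(\ep\partial+a)E=(\ov w-\Be w)E,\qquad(\ep\partial+a)w=F:=(\ep\partial p)E+|w|^2-w\,\Be w.
\end{equation}
Integrating the second identity, we obtain
$$
a\int w-\|p\|^2_{L^2}=\int(\ep\partial p)E-\int w\,\Be w.
$$
By the first identity in (\ref{E}) and integration by parts,
$$
\Big|a\int(\ep\partial p)E\Big|\le\|\ep^2\partial^2p\|_{L^1}+2\|\ep\partial p\|_{L^2}\|p\|_{L^2}.
$$
The operator $\Be$ is symmetric and commutes with $\partial$, so $\int(\partial w)\,\Be w=0$. Hence
$$
\Big|a\int w\,\Be w\Big|=\Big|\int F\,\Be w\Big|\le\big(\|\ep\partial p\|_{L^2}+C\|p\|_{L^4}^2\big)\|p\|_{L^2}.\qquad\blacksquare
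$$

\end{document}
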